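\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\allowdisplaybreaks

\title{Disjoint Directed Cycles at Minimum Out-Degree \((2+o(1))k\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that minimum out-degree \(2k+O(k^{3/4}\sqrt{\log k})\) forces \(k\)
vertex-disjoint directed cycles.  This establishes the asymptotic form of the
Bermond--Thomassen conjecture of 1981, which predicts the value \(2k-1\); the
previous bound was \(18k\).  We also show that every \(r\)-regular digraph has
\((1/2-o(1))r^2\) arc-disjoint directed cycles, which is the asymptotic form of
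a conjecture of Alon, McDiarmid and Molloy.  Both leading constants are best
possible.  The proofs normalize a dual weighting once for each vertex, using
potentials of a minimum-weight perfect matching, and then compare these
normalizations in pairs.
\end{abstract}

\section{Introduction}

Let \(f(k)\) be the least integer such that every digraph of minimum out-degree
at least \(f(k)\) contains \(k\) vertex-disjoint cycles.  Here and below,
digraphs are finite and nonempty and have no loops or parallel arcs, and all
cycles are directed.  Cycles of length two are allowed.  Bermond and Thomassen
conjectured in 1981 that \(f(k)=2k-1\)~\cite{BermondThomassen}.  The complete
digraph on \(2k-1\) vertices shows that \(f(k)\geq2k-1\).

Thomassen proved that \(f(2)=3\) and that \(f(k)\leq(k+1)!\)~\cite{Thomassen}.
Lichiardopol, P\'or and Sereni settled the case \(k=3\)~\cite{LPS}, and
Bang-Jensen, Bessy and Thomass\'e proved the conjecture for
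tournaments~\cite{BBT}.  A relaxation was studied recently in~\cite{BMSSW}.
For general digraphs, the first linear bound was Alon's
\(f(k)\leq64k\)~\cite{Alon}.  The best previous bound known to us is
\(f(k)\leq18k\), due to Buci\'c~\cite{Bucic}.

Write \(\delta^+(D)\) for the minimum out-degree of \(D\), and \(\nu(D)\) for
the largest number of vertex-disjoint cycles in \(D\).  Our main result
determines \(f(k)\) asymptotically.

\begin{theorem}\label{thm:main}
There is an absolute constant \(K\) such that, for every integer \(r\geq1\),
every digraph \(D\) with \(\delta^+(D)\geq r\) satisfies
\[
    \nu(D)\geq\frac r2-Kr^{3/4}\sqrt{\log(r+1)}.
\]
Consequently \(f(k)=2k+O(k^{3/4}\sqrt{\log k})\).
\end{theorem}

Theorem~\ref{thm:main} rests on a fractional statement that has no error term.
Let \(\nu^*(D)\) be the largest total of a nonnegative weighting of the cycles
of \(D\) in which the cycles through each vertex have total weight at most one.

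\begin{theorem}\label{thm:frac}
Every digraph \(D\) satisfies \(\nu^*(D)\geq\delta^+(D)/2\).
\end{theorem}

The method also applies to arc-disjoint cycles.  Alon, McDiarmid and Molloy
conjectured that every \(r\)-regular digraph contains \(\binom{r+1}2\) of them,
which is the number in the complete digraph on \(r+1\) vertices, and they proved
a lower bound of order \(r^2\)~\cite{AMM}.  Repeated use of Buci\'c's theorem
gives \((1/36-o(1))r^2\).  We obtain the conjectured leading constant under a
weaker hypothesis than regularity.  Call a digraph \emph{Eulerian} if every
vertex has equal in-degree and out-degree; connectivity is not required.

\begin{theorem}\label{thm:arc}
For every \(\eps>0\) there is an \(r_0\) such that, for all \(r\geq r_0\) and
all \(n\), every Eulerian digraph with \(n\) vertices and at least \(rn\) arcs
contains at least \((1/2-\eps)r^2\) arc-disjoint cycles.
\end{theorem}

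These theorems settle the asymptotic forms of the two conjectures.  We do not
prove the exact values \(2k-1\) and \(\binom{r+1}2\).

Our starting point is the matching gauge of He and Cheng~\cite{HeCheng}, who
used it to find fractional triangle decompositions of tripartite graphs.  They
shift a dual weighting by the potentials of a minimum-weight perfect matching.
The shifted weights on one bipartite pair are nonnegative and vanish on the
matching, and a divisibility condition keeps the total fixed.  In our setting
the matching consists of a loop at each vertex, and the distances from any root
supply potentials for it.  Two further ideas are needed.  First, we use all
roots at once, and pair the gauges of two roots that have a common
out-neighbor.  Second, since a general digraph satisfies no divisibility
condition, we create one by the matrix scaling of Sinkhorn and
Knopp~\cite{SinkhornKnopp}.  The row multipliers then tell us how to weight the
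roots.

Two earlier results are close to the resulting dual inequalities.  Chv\'atal
and Szemer\'edi showed that an \(n\)-vertex digraph of minimum out-degree
\(r\geq1\) has a cycle of length at most \(2n/(r+1)\)~\cite{ChvatalSzemeredi},
which covers the constant weightings in the dual of Theorem~\ref{thm:frac}.
Huang, Ma, Shapira, Sudakov and Yuster showed that every feedback arc set of an
Eulerian digraph with \(n\) vertices and \(rn\) arcs has size at least
\(r(r+1)/2\)~\cite{HMSSY}.  This covers the zero--one weightings in the dual of
Lemma~\ref{lem:fracarc} below.

Section~\ref{sec:dual} develops the gauges and proves Theorem~\ref{thm:frac}.
Section~\ref{sec:rounding} rounds the fractional packing to obtain
Theorem~\ref{thm:main}, and Section~\ref{sec:arc} proves Theorem~\ref{thm:arc}.

\section{Dual normalization}\label{sec:dual}

Let \(D=(V,E)\) be a digraph.  We write \(N^+(v)\) and \(N^-(v)\) for the
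out-neighborhood and in-neighborhood of \(v\), write \(d^+(v)\) and \(d^-(v)\)
for their sizes, and put \(N^-[v]=N^-(v)\cup\{v\}\).  For a vector \(y\) indexed
by \(V\) and a set \(S\subseteq V\), let \(y(S)=\sum_{v\in S}y_v\).  For a
cycle \(C\), let \(y(C)=y(V(C))\).  Logarithms are natural.

Let \(\mu(D)\) be the largest number of arc-disjoint cycles in \(D\).  Define
\(\mu^*(D)\) like \(\nu^*(D)\), but with the constraint imposed at each arc
instead of each vertex.  A weighting \(\ell:E\to[0,\infty)\) is
\emph{admissible} if every cycle has \(\ell\)-length at least one.  Linear
programming duality gives
\begin{align}
 \nu^*(D)&=\min\{y(V):y\geq0,\ y(C)\geq1\text{ for every cycle }C\},
 \label{eq:dual-vertex}\\
 \mu^*(D)&=\min\Bigl\{\sum_{uv\in E}\ell_{uv}:\ell\text{ is admissible}\Bigr\}.
 \label{eq:dual-arc}
\end{align}

Put \(E^\circ=E\cup\{vv:v\in V\}\), and extend each admissible weighting by
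\(\ell_{vv}=0\).  The added loops never count as cycles.  If \(E^\circ\) is
viewed as a bipartite graph between two copies of \(V\), then the loops form a
perfect matching of minimum weight.  Each vertex \(z\) yields an optimal dual
solution of this assignment problem, through the familiar reweighting by
distances~\cite{EdmondsKarp}.  The useful feature of these solutions is
property~(iii) below.  Call \(w:E^\circ\to[0,\infty)\) a \emph{circulation} if
\(\sum_uw_{uv}=\sum_uw_{vu}\) for every \(v\in V\).

\begin{lemma}[Rooted gauges]\label{lem:gauge}
For every admissible \(\ell\) there are weightings \(\ell^z\) of \(E^\circ\),
one for each \(z\in V\), with the following properties.
\begin{enumerate}
\item[\textup{(i)}] Each \(\ell^z\) is nonnegative and vanishes on the loops.
\item[\textup{(ii)}] For every \(z\) and every circulation \(w\),
\[
   \sum_{uv\in E^\circ}w_{uv}\ell^z_{uv}=\sum_{uv\in E^\circ}w_{uv}\ell_{uv}.
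\]
\item[\textup{(iii)}] If \(u\) and \(z\) are distinct vertices of \(N^-[v]\),
then \(\ell^z_{uv}+\ell^u_{zv}\geq1\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\pi_z(v)\) be the minimum of \(1\) and the \(\ell\)-distance from \(z\)
to \(v\), where the distance is infinite if there is no path.  Then
\(\pi_z(z)=0\), and \(\pi_z(v)\leq\pi_z(u)+\ell_{uv}\) for all
\(uv\in E^\circ\).  Set
\[
    \ell^z_{uv}=\ell_{uv}+\pi_z(u)-\pi_z(v).
\]
Property~(i) follows at once.  The two sides of (ii) differ by
\[
    \sum_{v\in V}\pi_z(v)\Bigl(\sum_uw_{vu}-\sum_uw_{uv}\Bigr)=0.
\]
For (iii), regroup the terms as
\[
 \ell^z_{uv}+\ell^u_{zv}
 =\bigl(\ell_{uv}-\pi_u(v)\bigr)+\bigl(\ell_{zv}-\pi_z(v)\bigr)
  +\bigl(\pi_z(u)+\pi_u(z)\bigr).
\]
The first two brackets are nonnegative.  If the third were less than one, then
shortest paths from \(z\) to \(u\) and from \(u\) to \(z\) would form a nonempty
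closed walk in \(D\) of length less than one.  This walk would contain a cycle,
contrary to admissibility.
\end{proof}

The pairing in (iii) can be used when the two paired terms carry equal
coefficients.  This happens for circulations of product form.

\begin{lemma}[Pairing inequality]\label{lem:pair}
Let \(\ell\) be admissible.  Suppose that \(a\) and \(b\) are positive vectors
such that \(w_{uv}=a_ub_v\), for \(uv\in E^\circ\), is a circulation.  Then
\[
 a(V)\sum_{uv\in E^\circ}w_{uv}\ell_{uv}
 \geq\sum_{v\in V}b_v\sum_{\{u,z\}\subseteq N^-[v]}a_ua_z,
\]
where the inner sum is over unordered pairs of distinct vertices.
\end{lemma}

\begin{proof}
Multiply the identity in Lemma~\ref{lem:gauge}(ii) by \(a_z\) and sum over
\(z\).  By (i) we may discard terms, so
\[
\begin{split}
 a(V)\sum_{uv\in E^\circ}w_{uv}\ell_{uv}
 &=\sum_{v\in V}b_v\sum_{u\in N^-[v]}\sum_{z\in V}a_ua_z\ell^z_{uv}\\
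 &\geq\sum_{v\in V}b_v\sum_{\{u,z\}\subseteq N^-[v]}
      a_ua_z\bigl(\ell^z_{uv}+\ell^u_{zv}\bigr).
\end{split}
\]
Now apply (iii).
\end{proof}

A suitable circulation exists in every strongly connected digraph.  This is a
case of the Sinkhorn--Knopp theorem~\cite{SinkhornKnopp}, and we include the
standard entropy proof.

\begin{lemma}[Scaling]\label{lem:scaling}
If \(D\) is strongly connected, then there are positive vectors \(a\) and \(b\)
such that the matrix with entries \(w_{uv}=a_ub_v\) on \(E^\circ\), and zero
elsewhere, is doubly stochastic.
\end{lemma}

\begin{proof}
Let \(Q\) be the polytope of doubly stochastic matrices supported on
\(E^\circ\).  It contains the identity.  Every arc lies on a cycle, and a cycle
together with the loops at all other vertices is a permutation matrix in \(Q\).
Averaging gives a point \(w^0\in Q\) that is positive on all of \(E^\circ\).

Let \(w\) maximize \(-\sum w_{uv}\log w_{uv}\) over \(Q\).  If \(w\) vanished
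somewhere on \(E^\circ\), the derivative in the direction \(w^0-w\) would be
\(+\infty\).  So \(w\) is positive on \(E^\circ\), and Lagrange multipliers for
the row and column equations give \(\log w_{uv}=\alpha_u+\beta_v\) there.  Take
\(a_u=e^{\alpha_u}\) and \(b_v=e^{\beta_v}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
Some strong component of \(D\) has no arc leaving it, and its minimum out-degree
is at least \(\delta^+(D)\).  We may therefore assume that \(D\) is strongly
connected.  Take \(a,b,w\) from Lemma~\ref{lem:scaling}.  Being doubly
stochastic, \(w\) is a circulation.

Let \(y\) be feasible in \eqref{eq:dual-vertex}, and put \(\ell_{uv}=y_v\) for
\(uv\in E\).  Then \(\ell\) is admissible, and the column equations give
\[
    \sum_{uv\in E^\circ}w_{uv}\ell_{uv}=\sum_{v\in V}(1-w_{vv})y_v\leq y(V).
\]
The column equations also say that \(b_v\,a(N^-[v])=1\).  Together with the row
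equations, this yields
\begin{align*}
 2\sum_{v\in V}b_v\sum_{\{u,z\}\subseteq N^-[v]}a_ua_z
 &=\sum_{v\in V}b_v\,a(N^-[v])^2-\sum_{uv\in E^\circ}a_uw_{uv}\\
 &=\sum_{v\in V}a(N^-[v])-a(V)\\
 &=\sum_{u\in V}a_ud^+(u)\geq\delta^+(D)\,a(V).
\end{align*}
Lemma~\ref{lem:pair} now gives \(y(V)\geq\delta^+(D)/2\), and the theorem
follows from \eqref{eq:dual-vertex}.
\end{proof}

We shall use the theorem in the following form.  If \(\delta^+(D)\geq1\) and
\(y\) is any nonnegative vertex weighting, then
\begin{equation}\label{eq:light}
    y(C)\leq\frac{2y(V)}{\delta^+(D)}\qquad\text{for some cycle }C.
\end{equation}
Indeed, an optimal fractional packing \((x_C)\) has
\(\sum_Cx_Cy(C)\leq y(V)\) and \(\sum_Cx_C\geq\delta^+(D)/2\).

\section{Adaptive rounding}\label{sec:rounding}

We delete cycles one at a time.  Each is chosen by \eqref{eq:light}, with
weights that protect the vertices whose out-degree is currently small.  Each
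deletion then lowers a smoothed minimum out-degree by at most \(2+o(1)\).
The smoothing requires a polynomial bound on the number of vertices.  Put
\[
    q(r)=\min\{\nu(D):\delta^+(D)\geq r\}.
\]
The next lemma combines a contraction argument of Thomassen~\cite{Thomassen}
with a counting argument of Alon~\cite{Alon}.

\begin{lemma}[Order reduction]\label{lem:order}
Let \(r\geq3\) be an integer.  Either \(q(r)\geq q(r-2)+1\), or there is a
digraph \(D\) on at most \(r^3\) vertices with \(\delta^+(D)\geq r\) and
\(\nu(D)=q(r)\).
\end{lemma}

\begin{proof}
Among the digraphs with \(\delta^+\geq r\) and \(\nu=q(r)\), let \(D\) have the
fewest vertices, say \(n\), and subject to this the fewest arcs.  By minimality,
every out-degree equals \(r\) and every vertex has an in-neighbor.  If \(D\) has
a cycle of length two, then deleting its vertices shows that
\(q(r)\geq q(r-2)+1\).  Assume that it has none.

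We claim that the ends of every arc \(uv\) have a common in-neighbor.
Otherwise, delete \(u\) and replace each arc \(xu\) by \(xv\).  This creates no
loop and no parallel arcs, and it preserves all remaining out-degrees.  All new
arcs end at \(v\), so a family of disjoint cycles uses at most one of them, and
that arc can be rerouted through \(u\).  Thus \(\nu\) has not increased,
contrary to the choice of \(D\).

By the claim, each set \(N^-(v)\) induces a nonempty digraph in which every
vertex has an in-neighbor.  Hence \(N^-(v)\) contains a cycle.  Form an
undirected graph by joining two vertices when they have a common in-neighbor.
It has at most \(n\binom r2\) edges, so by Tur\'an's theorem it has an
independent set of size at least \(n/(r^2-r+1)\).  The vertices of this set have
disjoint in-neighborhoods, whence \(q(r)\geq n/r^2\).  The complete digraph on
\(r+1\) vertices shows that \(q(r)\leq r\), and so \(n\leq r^3\).
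\end{proof}

In the next three lemmas, \(r\) is a sufficiently large integer and
\[
 \eps=4r^{-1/4}\sqrt{\log r},\qquad
 m=\frac{3\log r}{\eps},\qquad
 p=\frac{\eps}{2m},\qquad
 \gamma=\frac{2(1+\eps)}{(1-\eps)^2}.
\]
In particular, \(m\geq1\) and \(p<\eps<1/10\).  We first arrange that the cycle
in \eqref{eq:light} meets only a small part of every out-neighborhood.

\begin{lemma}[Thin cycle]\label{lem:thin}
Let \(G\) be a digraph with vertex set \(W\), where \(|W|\leq r^3\) and
\(s=\delta^+(G)\geq r/2\).  For every nonnegative weighting \(y\) of \(W\),
there is a cycle \(C\) such that
\[
 y(C)\leq\frac{1+\eps}{1-\eps}\cdot\frac{2y(W)}s
 \qquad\text{and}\qquad
 |N^+(v)\cap V(C)|\leq2p\,d^+(v)\quad(v\in W).
\]
\end{lemma}

\begin{proof}
Form \(U\subseteq W\) by keeping each vertex independently with probability
\(p\).  By Chernoff's inequality, the bounds
\begin{equation}\label{eq:sample}
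 (1-\eps)p\,d^+(v)\leq|N^+(v)\cap U|\leq(1+\eps)p\,d^+(v)
\end{equation}
fail for a given \(v\) with probability at most
\[
 2\exp\Bigl(-\frac{\eps^2pr}6\Bigr)
 =2\exp\Bigl(-\frac{\eps^4r}{36\log r}\Bigr)\leq2r^{-7}.
\]
By Markov's inequality, \(y(U)\leq(1+\eps)p\,y(W)\) with probability at least
\(\eps/(1+\eps)\), which exceeds \(2r^{-4}\).  So some \(U\) satisfies this
bound as well as \eqref{eq:sample} for all \(v\in W\).  Then \(G[U]\) is
nonempty and has minimum out-degree at least \((1-\eps)ps>0\).  Applying
\eqref{eq:light} to \(G[U]\) gives a cycle with the first property.  The second
follows from the upper bound in \eqref{eq:sample}.
\end{proof}

Our potential is a pessimistic estimator in the spirit of
Raghavan~\cite{Raghavan}.  For a digraph \(G\) with \(\delta^+(G)\geq1\), let
\[
    \Phi(G)=\sum_{v\in V(G)}d^+(v)^{-m},\qquad \rho(G)=\Phi(G)^{-1/m}.
\]
Since \(r^{-3/m}=e^{-\eps}\geq1-\eps\), every such \(G\) on at most \(r^3\)
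vertices satisfies
\begin{equation}\label{eq:soft}
    (1-\eps)\delta^+(G)\leq\rho(G)\leq\delta^+(G).
\end{equation}

\begin{lemma}[One-step bound]\label{lem:step}
If \(G\) has at most \(r^3\) vertices and \(\delta^+(G)\geq r/2\), then \(G\)
has a cycle \(C\) such that \(G'=G-V(C)\) is nonempty, \(\delta^+(G')\geq1\),
and
\[
    \rho(G')\geq\rho(G)-\gamma.
\]
\end{lemma}

\begin{proof}
Let \(W=V(G)\) and \(s=\delta^+(G)\), and take all degrees and neighborhoods in
\(G\).  Define
\[
    y_u=\sum_{v\in N^-(u)}d^+(v)^{-m-1}\qquad(u\in W).
\]
Each \(v\) contributes to \(d^+(v)\) of these sums, so \(y(W)=\Phi(G)\).  Let
\(C\) be the cycle given by Lemma~\ref{lem:thin}, and put
\(x_v=|N^+(v)\cap V(C)|/d^+(v)\).  Then
\[
    y(C)=\sum_{v\in W}d^+(v)^{-m}x_v.
\]
As \(x_v\leq2p<1\), every vertex has an out-neighbor outside \(C\).  Hence
\(G'\) is nonempty and \(\delta^+(G')\geq1\).  Moreover \(mx_v\leq\eps\), so
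Bernoulli's inequality gives
\[
    (1-x_v)^{-m}\leq\frac1{1-mx_v}\leq1+\frac{mx_v}{1-\eps}.
\]
It follows that
\[
 \Phi(G')\leq\sum_{v\in W}d^+(v)^{-m}(1-x_v)^{-m}
 \leq\Phi(G)+\frac{m\,y(C)}{1-\eps}
 \leq\Phi(G)\Bigl(1+\frac{m\gamma}s\Bigr)
 \leq\Phi(G)e^{m\gamma/s}.
\]
Therefore \(\rho(G')\geq\rho(G)e^{-\gamma/s}\geq\rho(G)-\gamma\rho(G)/s\).
Finally, \(\rho(G)\leq s\) by \eqref{eq:soft}.
\end{proof}

\begin{lemma}[Degree halving]\label{lem:half}
If \(D\) has at most \(r^3\) vertices and \(\delta^+(D)\geq r\), then
\[
    \nu(D)\geq q(\lceil r/2\rceil)+\frac r4-6r^{3/4}\sqrt{\log r}.
\]
\end{lemma}

\begin{proof}
Let \(t=\lfloor(1/2-\eps)r/\gamma\rfloor\).  By \eqref{eq:soft},
\(\rho(D)\geq(1-\eps)r\).  After \(i\leq t\) applications of
Lemma~\ref{lem:step}, the remaining digraph \(D_i\) satisfies
\[
    \delta^+(D_i)\geq\rho(D_i)\geq(1-\eps)r-i\gamma\geq r/2.
\]
So the lemma can indeed be applied \(t\) times, and
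\(\nu(D)\geq t+\nu(D_t)\geq t+q(\lceil r/2\rceil)\).  Since
\(2/\gamma\geq(1-\eps)^3\geq1-3\eps\), we have
\[
 t\geq\frac r2\Bigl(\frac12-\eps\Bigr)(1-3\eps)-1
 \geq\frac r4-\frac{5\eps r}4-1
 \geq\frac r4-6r^{3/4}\sqrt{\log r}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(g(r)=r^{3/4}\sqrt{\log(r+1)}\), an increasing function.  Choose
\(r_1\geq3\) so that, for all \(r\geq r_1\), Lemma~\ref{lem:half} holds and
\(g(\lceil r/2\rceil)\leq\frac23g(r)\).  This is possible because
\(2^{-3/4}<2/3\).  Choose \(K\geq18\) so that
\begin{equation}\label{eq:goal}
    q(r)\geq r/2-Kg(r)
\end{equation}
for \(1\leq r<r_1\).  We prove \eqref{eq:goal} for \(r\geq r_1\) by induction.
If the first alternative of Lemma~\ref{lem:order} holds, then
\[
    q(r)\geq q(r-2)+1\geq r/2-Kg(r-2)\geq r/2-Kg(r).
\]
If the second holds, then Lemma~\ref{lem:half} gives
\[
 q(r)\geq\Bigl(\frac r4-\frac23Kg(r)\Bigr)+\frac r4-6g(r)\geq\frac r2-Kg(r).
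\]
This proves \eqref{eq:goal}.  For large \(k\), the integer
\(r=2k+\lceil2Kg(3k)\rceil\) is at most \(3k\), so \(q(r)\geq k\).  Thus
\(2k-1\leq f(k)\leq2k+\lceil2Kg(3k)\rceil\).
\end{proof}

\begin{remark}
The whole error term comes from the rounding.  Sampling in
Lemma~\ref{lem:thin} needs \(p\) to be at least of order
\(\eps^{-2}r^{-1}\log r\), while the linearization in Lemma~\ref{lem:step} needs
\(p\) to be at most of order \(\eps^2/\log r\).  These two requirements produce
the exponent \(3/4\).  The exact Bermond--Thomassen conjecture is equivalent to
Theorem~\ref{thm:frac} with \(\nu\) in place of \(\nu^*\).
\end{remark}

\section{Arc-disjoint cycles in Eulerian digraphs}\label{sec:arc}

In an Eulerian digraph the constant weighting is already a circulation, so no
scaling is needed.  We write \(|H|\) and \(e(H)\) for the numbers of vertices
and arcs of a digraph \(H\).

\begin{lemma}[Fractional arc packing]\label{lem:fracarc}
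If \(D\) is Eulerian and \(r=e(D)/|D|\), then \(\mu^*(D)\geq r(r+1)/2\).
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:pair} with \(a_v=b_v=1\) for all \(v\).  By convexity,
every admissible \(\ell\) satisfies
\[
 |D|\sum_{uv\in E}\ell_{uv}\geq\sum_{v\in V}\binom{d^-(v)+1}2
 \geq|D|\,\frac{r(r+1)}2.
\]
Now use \eqref{eq:dual-arc}.
\end{proof}

Nutov and Yuster~\cite{NutovYuster} proved that for every \(\xi>0\) there is an
\(n_0\) such that every digraph \(G\) on \(n\geq n_0\) vertices satisfies
\begin{equation}\label{eq:NY}
    \mu(G)\geq\mu^*(G)-\xi n^2.
\end{equation}
To use this we must pass to an Eulerian digraph on \(O(r)\) vertices while
losing almost no average degree.  The next two lemmas do so by expansion and
splitting off.  Gir\~ao and Letzter used these tools to find immersions of
complete digraphs~\cite{GiraoLetzter}, where the loss of a constant factor is
acceptable.

\begin{lemma}[Dense subdigraph]\label{lem:dense}
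Let \(0<\eta<1/2\), let \(D\) be an Eulerian digraph with at least one arc, and
let \(r\) be the maximum of \(e(H)/|H|\) over its subdigraphs.  If
\(\mu(D)\leq r^2\), then \(D\) has a subdigraph \(H\) with
\(|H|\leq100r/\eta^4\) and \(e(H)\geq(1-2\eta)r|H|\).
\end{lemma}

\begin{proof}
Put \(x_0=8r/\eta^2\) and \(B(x)=\eta r\min\{x,x_0\}\).  Choose a family \(\cC\)
of arc-disjoint cycles and a subdigraph \(H\) of the Eulerian digraph
\(D'=D-E(\cC)\) so as to maximize
\begin{equation}\label{eq:score}
    \frac{e(H)+B(|H|)}{|H|}+\frac{\eta|\cC|}r.
\end{equation}
Write \(h=|H|\).  The maximum is at least \(r\), while \(B(h)/h\) and
\(\eta|\cC|/r\) are each at most \(\eta r\).  Hence
\(e(H)\geq(1-2\eta)rh\).  Suppose for a contradiction that \(h>100r/\eta^4\),
and note that then \(h\geq2x_0\).  Maximality has two consequences.
\begin{enumerate}
\item[(a)] Every cycle of \(D'\) contains at least \(\eta h/r\) arcs of \(H\).
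Otherwise, adding the cycle to \(\cC\) and deleting its arcs from \(H\) would
increase \eqref{eq:score}.
\item[(b)] If \(S\subseteq V(H)\) and \(1\leq s=|S|\leq h/2\), then at least
\(B(s)\) arcs of \(H\) have exactly one end in \(S\).  Indeed, with
\(\sigma=(e(H)+B(h))/h\) we have
\[
 e(H[S])+B(s)\leq\sigma s,\qquad e(H-S)+B(h-s)\leq\sigma(h-s).
\]
Add these inequalities and use \(B(h-s)=B(h)\).
\end{enumerate}

Give the arcs of \(H\) length one and all other arcs of \(D'\) length zero.  Fix
an arc \(uv\) of \(H\).  For an integer \(t\geq0\), let \(R_t\) be the set of
vertices at distance at most \(t\) from \(v\) in \(D'\), and put
\(s_t=|R_t\cap V(H)|\geq1\).  Let \(c_t\) be the number of arcs of \(D'\)
leaving \(R_t\).  Each such arc belongs to \(H\), and its head has distance
exactly \(t+1\) from \(v\).  Therefore
\[
    c_t\leq s_t(s_{t+1}-s_t),\qquad \sum_{t\geq0}c_t\leq e(H)\leq rh.
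\]
Since \(D'\) is Eulerian, exactly \(c_t\) arcs enter \(R_t\).  So (b) gives
\(c_t\geq B(s_t)/2\) whenever \(s_t\leq h/2\).

If \(s_t\leq x_0\), it follows that \(s_{t+1}\geq s_t+\eta r/2\).  This case
therefore occurs for at most \(16/\eta^3+1\) values of \(t\).  If
\(x_0<s_t\leq h/2\), then \(c_t\geq4r^2/\eta\), which occurs for at most
\(\eta h/(4r)\) values of \(t\).  Thus more than half of the vertices of \(H\)
can be reached from \(v\) within distance
\[
    T=\frac{16}{\eta^3}+1+\frac{\eta h}{4r}.
\]
The same argument with all arcs reversed shows that more than half of them can
reach \(u\) within distance \(T\).  So a shortest path from \(v\) to \(u\),
together with the arc \(uv\), is a cycle of \(D'\) with at most
\[
    2T+1=\frac{32}{\eta^3}+3+\frac{\eta h}{2r}<\frac{\eta h}r
\]
arcs of \(H\).  Here we used \(\eta h/(2r)>50/\eta^3\).  This contradicts (a).
\end{proof}

\begin{lemma}[Rebalancing]\label{lem:balance}
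Let \(H\) be a subdigraph of an Eulerian digraph \(D\).  Then there is an
Eulerian digraph \(G\) on \(V(H)\) with \(e(G)\geq e(H)-|H|\) and
\(\mu(G)\leq\mu(D)\).
\end{lemma}

\begin{proof}
Consider a set \(F\) of exactly \(e(H)\) ordered pairs from \(V(H)\) and a
multiset \(P\) of ordered pairs from \(V(D)\), with loops allowed in both.  Call
\((F,P)\) \emph{valid} if every vertex has equal in-degree and out-degree in the
multiset \(F+P\), and the pairs \(xy\) of \(F+P\) can be represented by pairwise
arc-disjoint nonempty trails of \(D\) from \(x\) to \(y\).  The choice
\((E(H),E(D)\setminus E(H))\) is valid.  Take a valid \((F,P)\) with \(|P|\)
minimum.

Then \(P\) has no loop, since a loop could be deleted.  Nor does it have two
pairs \(xy\) and \(yz\), since they could be replaced by \(xz\).  Suppose that
\(xy\in P\).  No pair of \(P\) enters \(x\) or leaves \(y\), so
\[
    d_F^-(x)>d_F^+(x),\qquad d_F^+(y)>d_F^-(y).
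\]
In particular \(x,y\in V(H)\).  Adding the two inequalities shows that
\(d_F^+(y)>d_F^+(x)\) or \(d_F^-(x)>d_F^-(y)\).  In the first case there is a
vertex \(z\) with \(yz\in F\) and \(xz\notin F\).  Delete \(xy\) from \(P\) and
replace \(yz\) by \(xz\) in \(F\), concatenating the two trails.  In the second
case there is a vertex \(z\) with \(zx\in F\) and \(zy\notin F\), and we delete
\(xy\) and replace \(zx\) by \(zy\).  Either change preserves validity and
decreases \(|P|\), which is impossible.

Hence \(P\) is empty.  Let \(G\) be obtained from \(F\) by deleting its loops,
of which there are at most \(|H|\).  Then \(G\) is Eulerian.  Arc-disjoint
cycles of \(G\) correspond to arc-disjoint nonempty closed trails of \(D\), and
each such trail contains a cycle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arc}]
We may assume that \(\eps<1/2\).  Put \(\eta=\eps/4\), and let \(D\) be the
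given digraph.  Increasing \(r\) if necessary, we may suppose that \(r\) is the
maximum of \(e(H)/|H|\) over the subdigraphs of \(D\).  If \(\mu(D)>r^2\), there
is nothing to prove.

Otherwise, for \(r\geq1/\eta\), Lemmas~\ref{lem:dense} and~\ref{lem:balance}
give an Eulerian digraph \(G\) with
\[
 \mu(G)\leq\mu(D),\qquad e(G)\geq(1-3\eta)r|G|,\qquad |G|\leq100r/\eta^4.
\]
By Lemma~\ref{lem:fracarc},
\(\mu^*(G)\geq(1-3\eta)^2r^2/2\geq(1/2-3\eta)r^2\).  Also \(|G|>r/2\), because
\(G\) has no parallel arcs.  For large \(r\) we may therefore apply
\eqref{eq:NY} with \(\xi=\eta^9/10^4\), and we obtain
\[
 \mu(D)\geq\mu(G)\geq\mu^*(G)-\eta r^2\geq\Bigl(\frac12-\eps\Bigr)r^2.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alon}
N.~Alon, Disjoint directed cycles,
\emph{J. Combin. Theory Ser. B} 68 (1996), 167--178.

\bibitem{AMM}
N.~Alon, C.~McDiarmid and M.~Molloy, Edge-disjoint cycles in regular directed
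graphs, \emph{J. Graph Theory} 22 (1996), 231--237.

\bibitem{BBT}
J.~Bang-Jensen, S.~Bessy and S.~Thomass\'e, Disjoint 3-cycles in tournaments: a
proof of the Bermond--Thomassen conjecture for tournaments,
\emph{J. Graph Theory} 75 (2014), 284--302.

\bibitem{BermondThomassen}
J.-C.~Bermond and C.~Thomassen, Cycles in digraphs---a survey,
\emph{J. Graph Theory} 5 (1981), 1--43.

\bibitem{BMSSW}
S.~Bessy, M.~Muis, J.-S.~Sereni, R.~Steiner and S.~Wiederrecht, A relaxation of
the Bermond--Thomassen conjecture, arXiv:2608.12948, 2026.

\bibitem{Bucic}
M.~Buci\'c, An improved bound for disjoint directed cycles,
\emph{Discrete Math.} 341 (2018), 2231--2236.

\bibitem{ChvatalSzemeredi}
V.~Chv\'atal and E.~Szemer\'edi, Short cycles in directed graphs,
\emph{J. Combin. Theory Ser. B} 35 (1983), 323--327.

\bibitem{EdmondsKarp}
J.~Edmonds and R.~M.~Karp, Theoretical improvements in algorithmic efficiency
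for network flow problems, \emph{J. ACM} 19 (1972), 248--264.

\bibitem{GiraoLetzter}
A.~Gir\~ao and S.~Letzter, Immersion of complete digraphs in Eulerian digraphs,
\emph{Israel J. Math.} 260 (2024), 401--425.

\bibitem{HeCheng}
H.~He and G.~Cheng, Fractional triangle decompositions at partite minimum degree
\(4n/5\), arXiv:2609.31758, 2026.

\bibitem{HMSSY}
H.~Huang, J.~Ma, A.~Shapira, B.~Sudakov and R.~Yuster, Large feedback arc sets,
high minimum degree subgraphs, and long cycles in Eulerian digraphs,
\emph{Combin. Probab. Comput.} 22 (2013), 859--873.

\bibitem{LPS}
N.~Lichiardopol, A.~P\'or and J.-S.~Sereni, A step toward the
Bermond--Thomassen conjecture about disjoint cycles in digraphs,
\emph{SIAM J. Discrete Math.} 23 (2009), 979--992.

\bibitem{NutovYuster}
Z.~Nutov and R.~Yuster, Packing directed cycles efficiently,
\emph{Discrete Appl. Math.} 155 (2007), 82--91.

\bibitem{Raghavan}
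P.~Raghavan, Probabilistic construction of deterministic algorithms:
approximating packing integer programs,
\emph{J. Comput. System Sci.} 37 (1988), 130--143.

\bibitem{SinkhornKnopp}
R.~Sinkhorn and P.~Knopp, Concerning nonnegative matrices and doubly stochastic
matrices, \emph{Pacific J. Math.} 21 (1967), 343--348.

\bibitem{Thomassen}
C.~Thomassen, Disjoint cycles in digraphs,
\emph{Combinatorica} 3 (1983), 393--396.

\end{thebibliography}

\end{document}
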